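\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}

\title[K\"ahler metrics on weakly complete surfaces]{K\"ahler metrics and projective embeddings of weakly complete surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q15, 32E05, 32U10, 32U40}

\begin{document}

\begin{abstract}
A noncompact complex surface need not be K\"ahler, even when it is diffeomorphic to $\R^4$. We ask what happens if the surface has a plurisubharmonic exhaustion function. By studying its compactly supported positive currents, we prove that such a surface always carries a complete K\"ahler metric, and we determine its K\"ahler cone. We also show that it embeds in $\PP^5$, unless it is fibred over an open Riemann surface and the number of components of the fibres, counted with multiplicity, is unbounded.
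\end{abstract}

\maketitle

\section{Introduction}

A complex manifold is \emph{weakly complete} if it admits a smooth plurisubharmonic exhaustion function. Grauert \cite{Gr} showed that such a manifold may have no nonconstant holomorphic functions. Much of the general theory, such as the embedding theorem of Takayama \cite{Ta} and the structure theorems of Napier and Ramachandran \cite{NR}, takes a positive line bundle or a K\"ahler metric as a hypothesis.

More is known in dimension two. Ohsawa \cite{Oh} proved that a weakly complete surface with a nonconstant holomorphic function is holomorphically convex. Mongodi, Slodkowski and Tomassini \cite{MST} classified the surfaces with a real-analytic exhaustion. Recently, Chen and Xiao \cite{CX} proved that any plurisubharmonic exhaustion of a surface can be replaced by a smooth one.

The existence of a K\"ahler metric is a different matter. A compact surface is K\"ahler exactly when its first Betti number is even (see \cite{Bu,La}). There is no such criterion for open surfaces, since $\R^4$ carries non-K\"ahler complex structures \cite{DKZ}; on the other hand, strongly pseudoconvex surfaces are projective \cite{Ba}. Our aim is to decide which noncompact weakly complete surfaces are K\"ahler and which are projective. To our knowledge, this was open even for real-analytic exhaustions.

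We call a surface $X$ \emph{fibred} if there is a proper holomorphic surjection $\pi:X\to R$, with connected fibres, onto a noncompact Riemann surface. If $\pi^*y=\sum m_CC$, the \emph{weight} of the fibre over $y$ is $w(y)=\sum m_C$. By an embedding we mean an injective holomorphic immersion.

\begin{theorem}\label{main}
Every connected noncompact weakly complete surface $X$ admits a complete K\"ahler metric. Moreover, exactly one of the following holds:
\begin{enumerate}
\item $X$ is not fibred, it has a positive line bundle and it embeds in $\PP^5$;
\item $X$ is fibred with bounded weights, it has a positive line bundle and it embeds in $\PP^5$;
\item $X$ is fibred with unbounded weights, and it has no positive line bundle.
\end{enumerate}
\end{theorem}

The proof also identifies the K\"ahler classes. Call \emph{cycle} a nonzero closed positive $(1,1)$-current with compact support. A cycle $T$ is \emph{null} if its homological self-intersection $T\cdot T$ vanishes. A \emph{negative curve} is a compact irreducible curve $C$ with $C\cdot C<0$.

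\begin{theorem}\label{cone}
Let $X$ be as above. If $X$ carries null cycles, their classes are all positive multiples of a single nonzero class $\tau\in H_2(X,\R)$. A class $a\in H^2(X,\R)$ contains a K\"ahler form, which can be taken complete, if and only if
\begin{equation}\label{NM}
\langle a,C\rangle>0\ \text{ for every negative curve }C,\qquad \langle a,\tau\rangle>0,
\end{equation}
the second condition being omitted if there are no null cycles. If $a$ is integral and satisfies \eqref{NM}, it is the Chern class of a positive line bundle.
\end{theorem}

Several of our tools are borrowed. The duality between metrics and positive currents is due to Sullivan and to Harvey and Lawson \cite{HL}; Sibony \cite{Si} applied it to the Levi problem. The passage from a Hodge index inequality to a K\"ahler current, and then to a K\"ahler form, follows Buchdahl \cite{Bu} and Lamari \cite{La}. Boundary identities like ours, and the ratios of holomorphic $1$-forms that they produce, are familiar in the K\"ahler setting \cite{GR,NR}. Domains bounded by levels of pluriharmonic functions also play a role in \cite{MST,CX}. The main new points are that no cycle is homologous to zero, and that the resulting classes can be chosen globally on $X$.

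\medskip

Section 2 proves an index inequality on pseudoconvex domains and deduces a positivity criterion in terms of cycles. Section 3 describes the cycles and their homology classes. In Section 4 we construct the positive classes, prove the two theorems and record some consequences.

\section{Preliminary results}

For a real $1$-form $\gamma$ we set $J\gamma=i(\gamma^{0,1}-\gamma^{1,0})$, so that $d^cu=Jdu$ and $du\wedge d^cu=2i\,\partial u\wedge\bar\partial u$. A \emph{pseudoconvex domain} is a connected, relatively compact open subset $D$ of a complex surface, with nonempty, smooth, Levi pseudoconvex boundary $bD$.

We fix an arbitrary Hermitian form $\omega$. The operator $u\mapsto\omega\wedge dd^cu$ is elliptic and has no term of order zero. Hence it satisfies the maximum principle and Hopf's lemma, and its Dirichlet problem on $D$ is solvable, with solutions smooth up to $bD$. If $u=0$ on $bD$ and $\omega\wedge dd^cu\geq0$, then $u\leq 0$ and
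\begin{equation}\label{L1}
\int_D|u|\,\omega^2=\int_D e\,\omega\wedge dd^cu\leq C_D\int_D\omega\wedge dd^cu,
\end{equation}
where $e$ solves the adjoint problem $dd^c(e\omega)=-\omega^2$, $e|_{bD}=0$.

On real $(1,1)$-forms $\beta$ with $\beta\wedge\omega=0$, the expression $\|\beta\|^2=-\int_D\beta\wedge\beta$ is the square of an $L^2$ norm.

\begin{lemma}\label{index}
Let $D$ be a pseudoconvex domain and $S$ a smooth real $(1,1)$-form with compact support in $D$. Let $u\in C^\infty(\overline D)$ be real, locally constant on $bD$, and such that $\omega\wedge dd^cu=\omega\wedge S$. Then
$$\|S-dd^cu\|^2\leq-\int_DS\wedge S+2\int_Du\,dd^cS.$$
\end{lemma}
\begin{proof}
By Stokes' theorem,
$$-\|S-dd^cu\|^2=\int_DS\wedge S-2\int_Du\,dd^cS+\int_{bD}d^cu\wedge dd^cu.$$
Near a component of $bD$ write $u=\mathrm{const}+g\rho$, with $\rho$ a defining function. On $bD$ we have $d^cu\wedge dd^cu=g^2\,d^c\rho\wedge dd^c\rho$, which is nonnegative by pseudoconvexity.
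\end{proof}

We identify $H^2_c(D,\R)$ with $H_2(D,\R)$. A closed real $(1,1)$-current $S$ with compact support in $D$ can be written as
\begin{equation}\label{smooth}
S=S_0+dd^cv,
\end{equation}
where $S_0$ is smooth and both $S_0$ and $v$ have compact support in $D$. To see this, glue local potentials by a partition of unity, using the potential $0$ outside the support of $S$. If $S'$ is another such current, then $S\cdot S'=\langle S',S_0\rangle$.

\begin{corollary}\label{hodge}
Let $D$ be a pseudoconvex domain.
\begin{enumerate}
\item If $S$ is a closed real $(1,1)$-current with compact support in $D$, then $S\cdot S\leq0$. If equality holds, then $S=dd^cu$, where $u$ is smooth up to the boundary near $bD$ and vanishes on $bD$.
\item Every locally constant function on $bD$ extends to a pluriharmonic function on $D$, smooth on $\overline D$.
\end{enumerate}
\end{corollary}
\begin{proof}
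Solve the Dirichlet problem and apply Lemma \ref{index}, to $S_0$ in the first case and to the zero form in the second.
\end{proof}

If $T$ is a null cycle in $D$, we call the function $u$ given by the corollary its \emph{potential}. It is plurisubharmonic and negative in $D$, and $du\neq0$ on $bD$ by Hopf's lemma. Thus $u$ is a pluriharmonic defining function near $bD$, and $bD$ is Levi-flat. Moreover
\begin{equation}\label{orth}
S\cdot T=\langle dd^cu,S_0\rangle=0
\end{equation}
for every $S$ as in \eqref{smooth}.

\medskip

Next we pair singular potentials with positive currents that are only $dd^c$-closed. We use Demailly's regularization theorem in the following form (\cite{De}; see also \cite[Theorem 3.2]{DP}).

\smallskip
\noindent\emph{Let $\psi$ be quasi-plurisubharmonic near a compact set $K$, with $dd^c\psi\geq\gamma$ for a continuous form $\gamma$, and let $\epsilon>0$. On a neighbourhood $U$ of $K$ there is a function $\psi'$ which is smooth outside a nowhere dense analytic set $Z\subset U$, tends to $-\infty$ along $Z$, and satisfies $dd^c\psi'\geq\gamma-\epsilon\omega$.}
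\smallskip

\noindent The references state it for compact manifolds. The construction glues approximations on finitely many coordinate balls, and applies unchanged near a compact set.

The cut-off argument below is a special case of results of Bassanelli \cite{Bs}; we include it for completeness.

\begin{lemma}\label{pairing}
Let $K$ be a compact subset of a complex surface. Suppose that $\theta+dd^c\psi\geq\gamma$ near $K$, with $\theta,\gamma$ smooth real $(1,1)$-forms and $\psi$ quasi-plurisubharmonic. Let $T$ be a positive $dd^c$-closed $(1,1)$-current supported in $K$, and let $\epsilon>0$. Then
$$T=\sum c_i[C_i]+T',\qquad \langle T',\theta\rangle\geq\langle T',\gamma-\epsilon\omega\rangle,$$
where the sum is finite, $c_i>0$, the $C_i$ are compact irreducible curves and $T'\geq0$.
\end{lemma}
\begin{proof}
Choose $U$, $Z$ and $\psi'$ as above, with $dd^c\psi'\geq\gamma-\theta-\epsilon\omega$, and put $T'=1_{U\setminus Z}T$. Let $\lambda$ be a smooth convex function, constant on $(-\infty,-1]$ and equal to the identity on $[1,+\infty)$. The functions $\psi_k=\lambda(\psi'+k)-k$ are smooth, and
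$$0=\langle T,dd^c\psi_k\rangle\geq\int\lambda'(\psi'+k)\,T\wedge(\gamma-\theta-\epsilon\omega).$$
Letting $k\to\infty$ gives the inequality in the statement.

We show that $T'$ is $dd^c$-closed. On $K$, the functions $g_k=1+\psi_k/k$ are uniformly bounded, converge to $1_{U\setminus Z}$, and satisfy $dd^cg_k\geq-A\omega/k$ for some constant $A$. Since $\langle T,dd^cg_k\rangle=0$, the measure $T\wedge dd^cg_k$ has total variation $O(1/k)$. Since $\langle T,dd^cg_k^2\rangle=0$, the same holds for $T\wedge dg_k\wedge d^cg_k$. For a test function $f$, expand the identity $\langle T,dd^c(fg_k)\rangle=0$ and use the Cauchy--Schwarz inequality. In the limit we obtain $\langle T',dd^cf\rangle=0$.

Hence $T''=1_ZT$ is positive and $dd^c$-closed. Let $P$ be the finite set of singular or isolated points of $Z$ in $K$. The same argument, with a function having logarithmic poles on $P$, shows that $1_PT''$ is $dd^c$-closed. It therefore vanishes, as we see by testing it on a function that is strictly plurisubharmonic near $P$.

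Near any other point of $Z\cap K$ we have $Z=\{z_2=0\}$. Testing on $dd^c(f|z_2|^2)$ gives $T''\wedge i\,dz_2\wedge d\bar z_2=0$. So $T''=h[Z]$ there, with $h\geq0$ harmonic. On the normalization of $Z$, the function $h$ extends superharmonically across the points over $P$, and it is harmonic there too because $dd^cT''=0$. Having compact support, $h$ is constant on the compact components and zero on the others.
\end{proof}

From now on, $X$ is a connected noncompact surface with a smooth plurisubharmonic exhaustion $\phi\geq0$. Fix $x_0\in X$ and regular values $\phi(x_0)<c_1<c_2<\cdots$ tending to infinity. Let $D_n$ be the component of $\{\phi<c_n\}$ containing $x_0$. The $D_n$ are pseudoconvex domains, $D_n\Subset D_{n+1}$, and their union is $X$. As $\phi$ is constant on connected compact curves, such a curve is contained in $D_n$ as soon as it meets it.

\begin{proposition}\label{criterion}
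Let $\theta$ be a smooth closed real $(1,1)$-form on $X$ such that $\langle T,\theta\rangle>0$ for every cycle $T$. Then $\theta+dd^c\psi$ is a complete K\"ahler form for some $\psi\in C^\infty(X)$.
\end{proposition}
\begin{proof}
Fix $n$. We claim that there are $\delta,C>0$ such that
\begin{equation}\label{dual}
\ell(\Omega):=\int\Omega\wedge(\delta\omega-\theta)\leq C\|dd^c\Omega\|_\infty
\end{equation}
for all smooth $(1,1)$-forms $\Omega\geq0$ with compact support in $D_n$.

If not, we find such forms $\Omega_k$ with
$$\int\Omega_k\wedge\omega=1,\qquad\int\Omega_k\wedge\theta<\frac1k,\qquad\|dd^c\Omega_k\|_\infty\to0.$$
Solve $\omega\wedge dd^cu_k=\omega\wedge\Omega_k$ on $D_{n+1}$, with zero boundary values. By \eqref{L1}, the $u_k$ are bounded in $L^1$. Since $\Omega_k\wedge\Omega_k\geq0$, Lemma \ref{index} gives $\|\Omega_k-dd^cu_k\|\to0$. A weak limit $T$ of a subsequence of $(\Omega_k)$ is therefore closed. It is a cycle with $\langle T,\theta\rangle\leq0$, a contradiction.

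By \eqref{dual}, the formula
$$p(f)=\inf_\Omega\big(C\|f+dd^c\Omega\|_\infty-\ell(\Omega)\big)$$
defines a finite sublinear functional on real test $4$-forms on $D_n$, and $p(f)\leq C\|f\|_\infty$. By the Hahn--Banach theorem there is a distribution $\psi\leq p$. It satisfies $\langle\psi,dd^c\Omega\rangle\geq\ell(\Omega)$, that is,
\begin{equation}\label{current}
\theta+dd^c\psi\geq\delta\omega\quad\text{on }D_n.
\end{equation}
In particular, $\psi$ is a quasi-plurisubharmonic function.

\medskip

Now let $K\subset X$ be compact, and suppose that no smooth function $\psi$ makes $\theta+dd^c\psi$ positive definite on $K$. Separate the affine space $\theta+dd^cC^\infty(X)$ from the open cone of positive definite continuous forms on $K$. We obtain a nonzero positive $dd^c$-closed current $T$, supported in $K$, with $\langle T,\theta\rangle\leq0$. Take $n$ with $K\subset D_n$ and apply Lemma \ref{pairing} to \eqref{current}, with $\epsilon=\delta/2$. Then
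$$\langle T,\theta\rangle\geq\sum c_i\int_{C_i}\theta+\frac\delta2\langle T',\omega\rangle>0,$$
which is again a contradiction.

\medskip

It remains to glue. Put $K_m=\{\phi\leq m\}$. Suppose that $\psi_m\in C^\infty(X)$ satisfies $\theta+dd^c\psi_m>0$ on $K_{m+2}$, and choose $\psi$ with $\theta+dd^c\psi>0$ on $K_{m+3}$. For large $A$, the function $\tilde\psi=\psi+A(\phi-m-1)$ is smaller than $\psi_m-1$ on $K_m$ and larger than $\psi_m+1$ on $\{m+\frac32\leq\phi\leq m+2\}$.

Let $\psi_{m+1}$ be a regularized maximum of $\psi_m$ and $\tilde\psi$ on $K_{m+2}$, and let it equal $\tilde\psi$ elsewhere. Then $\theta+dd^c\psi_{m+1}>0$ on $K_{m+3}$, and $\psi_{m+1}=\psi_m$ on $K_m$. The limit of the $\psi_m$ gives a K\"ahler form on $X$. After adding $dd^c\phi^2\geq2\,d\phi\wedge d^c\phi$, the exhaustion $\phi$ has bounded gradient, so the metric is complete.
\end{proof}

\section{Null cycles and compact curves}

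In order to use Proposition \ref{criterion}, we need to know the homology classes of the cycles. We first separate the negative curves from the rest.

\begin{lemma}\label{decomp}
Each $D_n$ contains only finitely many negative curves. Every cycle is the sum of a finite nonnegative combination of negative curves and of a current which is either zero or a null cycle.
\end{lemma}
\begin{proof}
Let $V\subseteq H_2(D_n,\R)$ consist of the classes of closed real $(1,1)$-currents with compact support. By Corollary \ref{hodge}, minus the intersection form is a Euclidean scalar product on the quotient of $V$ by its radical. Distinct negative curves give nonzero vectors with pairwise nonpositive scalar products, so there are finitely many of them.

Let $T$ be a cycle in $D_n$. For each negative curve $C$, the current $1_CT$ is a nonnegative multiple of $[C]$. Subtracting these currents, we obtain a closed positive current $S$ with no mass on negative curves. Write $S=S_0+dd^cv$ as in \eqref{smooth}, and apply Lemma \ref{pairing} to $S$, with $\theta=S_0$, $\psi=v$ and $\gamma=0$. The curves $C_i$ which occur are not negative, hence they are null, and $\int_{C_i}S_0=0$ by \eqref{orth}. Thus $S\cdot S\geq-\epsilon\langle S,\omega\rangle$ for every $\epsilon>0$, and so $S\cdot S=0$.
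\end{proof}

Null cycles have pluriharmonic potentials near the boundary, and we now compare such functions. By a \emph{pencil} we mean an open set with a proper holomorphic submersion, with connected fibres, onto a disc.

\begin{lemma}\label{collar}
Let $D$ be a pseudoconvex domain, $M$ a component of $bD$ and $N\subset\overline D$ a collar of $M$. Let $u,v\in C^\infty(N)$ be pluriharmonic and constant on $M$, with $du\neq0$ on $M$. Then either $v=\lambda u+\mu$ on $N$ for some $\lambda,\mu\in\R$, or every collar of $M$ contains a pencil.
\end{lemma}
\begin{proof}
We may assume that $u=0$ on $M$ and work in a thin collar $\{-\epsilon<u\leq0\}$ on which $du\neq0$. The holomorphic form $\partial u\wedge\partial v$ vanishes on $M$, hence identically. So $\partial v=g\,\partial u$, with $g$ holomorphic and real on $M$. Since both forms are closed, $dg\wedge\partial u=0$.

If $g$ is constant, we obtain the first alternative. Otherwise, let $F$ be a component of a regular fibre of $g$ in $\{-\epsilon<u<0\}$. Then $u$ is constant on $F$, so $F$ is compact. The function $g$ makes a suitable neighbourhood of $F$ into a pencil.
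\end{proof}

\begin{corollary}\label{ends}
If the boundary of a pseudoconvex domain has at least three components, then every collar of each of them contains a pencil.
\end{corollary}
\begin{proof}
Extend the characteristic functions of two boundary components to pluriharmonic functions $h_1,h_2$, by Corollary \ref{hodge}. The functions $1,h_1,h_2$ are linearly independent, and they remain so on every open set. By Hopf's lemma, $dh_1\neq0$ on the boundary. Now apply Lemma \ref{collar}.
\end{proof}

The next lemma is due to Nishino \cite{Ni}. Potentials give a short proof of it.

\begin{lemma}\label{nishino}
If $X$ contains a pencil, then $X$ is fibred.
\end{lemma}
\begin{proof}
We may assume that the pencil $W$ is relatively compact in $D_n$. Two distinct fibres $F,F'$ of $W$ are null cycles; let $u,u'$ be their potentials in $D_n$. The forms $\partial u$ and $\partial u'$ are closed and meromorphic, with poles exactly on $F$ and $F'$ respectively. Both $u$ and $u'$ are constant on the fibres of $W$, so $\partial u\wedge\partial u'=0$ on $W$, and hence on $D_n$. Therefore $g=\partial u/\partial u'$ is a nonconstant meromorphic function, and $dg\wedge\partial u=0$.

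Near a general point of a level curve of $g$, there are coordinates in which $g$ is a function of $z_2$ alone. Then $u$ is also a function of $z_2$ alone. So $u$ is constant, possibly $-\infty$, on every irreducible component of a level curve. It follows that $g$ has no indeterminacy point: the components through such a point would cover an open set, on which $u$ would be constant. As $u<0$ in $D_n$ and $u=0$ on $bD_n$, the connected components of the fibres of $g:D_n\to\PP^1$ are compact.

The Stein factorization of $g$ is thus a proper map $D_n\to R_n$, with connected fibres, onto a noncompact Riemann surface. Its fibres are the maximal connected compact curves of $X$ which meet $D_n$. Hence these maps are compatible as $n$ grows, and they define the required fibration.
\end{proof}

On a fibred surface we can prescribe the degrees of a cohomology class on all compact curves.

\begin{lemma}\label{leray}
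Let $\pi:X\to R$ be fibred, and let $A$ be $\Z$ or $\R$. Assign a number $d_C\in A$ to each irreducible component $C$ of each fibre $\pi^*y=\sum m_CC$, in such a way that $\sum m_Cd_C$ does not depend on $y$. Then there is $a\in H^2(X,A)$ with $\langle a,C\rangle=d_C$ for all $C$.
\end{lemma}
\begin{proof}
The numbers $d_C$ define a section of $R^2\pi_*A$. By the Leray spectral sequence, it comes from $H^2(X,A)$ provided that $H^2(R,\mathcal F)=0$, where $\mathcal F=R^1\pi_*A$.

The sheaf $\mathcal F$ is locally constant outside the discrete set of critical values. Let $R'$ be the complement of small open discs, with disjoint closures, around these values. Then $H^2(R,\mathcal F)$ is a quotient of $H^2(R',bR';\mathcal F)$. By Poincar\'e duality, the latter is the locally finite homology group $H_0^{\rm lf}(R';\mathcal F)$. This vanishes because $R'$ is connected and noncompact.
\end{proof}

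We come to the main result of this section. It is here that noncompact surfaces differ from compact ones: on a Hopf surface, the elliptic curves are null cycles homologous to zero.

\begin{proposition}\label{ray}
If $X$ carries null cycles, their classes in $H_2(X,\R)$ are all positive multiples of a single class $\tau\neq0$.
\end{proposition}
\begin{proof}
Let $T_0$ be a null cycle in $D=D_n$, with potential $u$. Choose $\epsilon>0$ such that $\{-\epsilon<u\leq0\}$ is a disjoint union of collars $N_1,\dots,N_p$ of the boundary components $M_1,\dots,M_p$, on which $u$ is pluriharmonic and $du\neq0$. Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,-\epsilon/2]$ and to $1$ near $0$. Let $\chi_j$ equal $\chi(u)$ on $N_j$ and $0$ elsewhere. Put
$$\Theta_j=d(\chi_j\,d^cu),\qquad\tau_j=[\Theta_j]\in H^2_c(D,\R).$$
On $N_j$ we have $\Theta_j=\chi'(u)\,du\wedge d^cu$. We shall use the following observation: if a $1$-current $\gamma$ equals $\lambda_jd^cu$ near $M_j$ for every $j$, then
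\begin{equation}\label{class}
[d\gamma]=\sum\lambda_j\tau_j.
\end{equation}
Indeed, $\gamma-\sum\lambda_j\chi_jd^cu$ has compact support. In particular, $[T_0]=\sum\tau_j$.

Suppose first that $X$ is fibred. Then $u$ is constant on the fibres, and $\sum\Theta_j$ is the pull-back of a nonzero, nonnegative $2$-form with compact support in $R$. So $[T_0]$ is a positive multiple of the class $\tau$ of a smooth fibre. Lemma \ref{leray}, with $d_C=1/w(y)$, shows that $\tau\neq0$.

\medskip

Suppose now that $X$ is not fibred. By Lemma \ref{nishino} it contains no pencil, so the first alternative of Lemma \ref{collar} always holds, and $p\leq2$ by Corollary \ref{ends}.

The potential of any null cycle $T$ in $D$ equals $\lambda_ju$ near $M_j$, with $\lambda_j>0$. Thus $[T]=\sum\lambda_j\tau_j$. If $p=2$, let $h$ be the pluriharmonic function equal to $1$ on $M_1$ and to $0$ on $M_2$. Near $M_j$ we have $dh=\mu_jdu$, with $\mu_1>0>\mu_2$. Applying \eqref{class} to $d^ch$ gives $\mu_1\tau_1+\mu_2\tau_2=0$. In both cases, $[T]$ is a positive multiple of $\tau_1$. Since $H_2(X,\R)$ is the direct limit of the groups $H_2(D_n,\R)$, it is enough to prove that $\tau_1\neq0$, for every $n$ such that $D_n$ contains $T_0$.

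Assume that $\Theta_1=d\beta$, with $\beta$ smooth, real and compactly supported. The form $\gamma=\chi_1d^cu-\beta$ is closed; it equals $d^cu$ near $M_1$ and vanishes near $M_2$, if $p=2$. As $\gamma$ is closed, $S=dJ\gamma$ is of type $(1,1)$. Moreover $S=d\big(J\gamma+d(\chi_1u)\big)$, and the form in parentheses has compact support. Hence $S\cdot S=0$.

By Corollary \ref{hodge}, $S=-dd^cf$ with $f=0$ on $bD$. By Lemma \ref{collar}, $f=\nu_ju$ near $M_j$ for some $\nu_j\in\R$. Both $\gamma+df$ and $J(\gamma+df)$ are closed, so $\sigma=(\gamma+df)^{1,0}$ is a closed holomorphic form on $D$. It satisfies
$$\sigma=(\nu_1-i)\,\partial u\ \text{ near }M_1,\qquad\sigma=\nu_2\,\partial u\ \text{ near }M_2.$$
If $p=2$, then $\sigma$ is a nonreal multiple of $\partial h$ near $M_1$ and a real multiple of $\partial h$ near $M_2$. This contradicts the identity theorem.

\medskip

We are left with the case $p=1$. After dividing $\sigma$ by $\nu_1-i$, we have $\sigma=\partial u$ on $N_1$. The form
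$$\Theta=(1-\chi_1)\,2i\,\sigma\wedge\bar\sigma$$
is closed, has compact support, and satisfies $\Theta\wedge\Theta=0$. By Corollary \ref{hodge}, $\Theta=dd^cv$ with $v=0$ on $bD$. If $G''=1-\chi$, then $v-G(u)$ is pluriharmonic on $N_1$ and constant on $M_1$. By Lemma \ref{collar}, we can choose $G$ so that $v=G(u)$ on $N_1$. In particular, for some constant $t$,
\begin{equation}\label{quad}
\partial v=(u-t)\,\sigma\quad\text{on }\{-\epsilon<u<-\epsilon/2\}.
\end{equation}

The set $D^\circ=\{u<-\epsilon/2\}$ is obtained from $D$ by removing a collar, so it is connected. On it $dd^cv=2i\,\sigma\wedge\bar\sigma$, hence $v$ is real-analytic there. By \eqref{quad} and analytic continuation, $\partial v\wedge\sigma=0$ on $D^\circ$. So $k=\partial v/\sigma$ is a real-analytic function on the connected set $D^\circ\setminus\{\sigma=0\}$. By \eqref{quad} again, $dk=\sigma+\bar\sigma$ on this set.

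Every loop in $D$ can be deformed into $D^\circ\setminus\{\sigma=0\}$. Therefore $\sigma+\bar\sigma$ has no periods, and $u|_{N_1}$ extends to a pluriharmonic function on $D$. This function vanishes on $bD$, hence identically, which contradicts $du\neq0$.
\end{proof}

\section{Positive classes on a weakly complete surface}

We can now identify the K\"ahler cone.

\begin{proof}[Proof of Theorem \ref{cone}]
The first assertion is Proposition \ref{ray}, and \eqref{NM} is clearly necessary. Conversely, by Lemma \ref{decomp}, a class $a$ satisfying \eqref{NM} is positive on every cycle.

As $X$ is connected and noncompact, $H^2(X,\OO)=0$ by Malgrange's theorem \cite{Ma}. If $\alpha$ is a real closed form representing $a$, we can thus write $\alpha^{0,2}=\bar\partial\beta$. Then $\theta=\alpha-d(\beta+\bar\beta)$ is of type $(1,1)$, and Proposition \ref{criterion} applies to it.

If $a$ is integral, the exponential sequence shows that it is the Chern class of a holomorphic line bundle. We take for $\theta$ the Chern form of a Hermitian metric on this bundle. The function given by Proposition \ref{criterion} changes the metric into one of positive curvature.
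\end{proof}

To prove Theorem \ref{main}, we have to find classes which satisfy \eqref{NM}. There are three situations:
\begin{enumerate}
\item[(a)] $X$ is fibred;
\item[(b)] $X$ carries no null cycle;
\item[(c)] $X$ carries a null cycle, but it is not fibred.
\end{enumerate}

In the first one, Lemma \ref{leray} does all the work.

\begin{proposition}\label{fibred}
If $X$ is fibred, it admits a complete K\"ahler metric. It has a positive line bundle if and only if the weights of the fibres are bounded.
\end{proposition}
\begin{proof}
Every compact irreducible curve lies in a fibre, and $\tau$ is the class of a smooth fibre. Lemma \ref{leray} with $d_C=1/w(y)$ gives a real class satisfying \eqref{NM}. If $w\leq B$ for an integer $B$, the choice $d_C=B!/w(y)$ gives an integral one. Conversely, if $L$ is positive, then $L\cdot\tau=\sum m_C\,L\cdot C\geq w(y)$ for every $y$.
\end{proof}

In the third situation, we need an integral class on the whole of $X$ which detects $\tau$. We obtain it by applying Corollary \ref{ends} to finite coverings.

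\begin{lemma}\label{integral}
In situation {\rm(c)}, there is $a_0\in H^2(X,\Z)$ with $\langle a_0,\tau\rangle>0$.
\end{lemma}
\begin{proof}
After discarding finitely many domains, we may assume that $D_1$ contains a null cycle. Then every $bD_n$ is Levi-flat.

Let $P$ be a component of $\overline D_{n+1}\setminus D_n$, and put $b^-P=P\cap bD_n$ and $b^+P=P\cap bD_{n+1}$. The set $b^-P$ is nonempty because $D_{n+1}$ is connected. The set $b^+P$ is nonempty by the maximum principle for $\phi$. The interior of $P$ is a pseudoconvex domain and contains no pencil. By Corollary \ref{ends}, $b^+P$ is connected.

We claim that $H_1(P,b^+P;\Z)=0$. Otherwise this finitely generated group surjects onto $\Z/q\Z$ for some $q\geq2$. We obtain a connected $q$-sheeted covering $\widetilde P\to P$ which is trivial over $b^+P$. Its interior is a pseudoconvex domain with at least $q+1\geq3$ boundary components. By Corollary \ref{ends}, there is a pencil in a thin collar of a component lying over $b^+P$. This collar is mapped injectively into $X$, which contradicts Lemma \ref{nishino}.

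By excision and Lefschetz duality,
$$H^3(\overline D_{n+1},\overline D_n;\Z)=\bigoplus_PH^3(P,b^-P;\Z)=\bigoplus_PH_1(P,b^+P;\Z)=0.$$
So every class in $H^2(\overline D_n,\Z)$ extends to $\overline D_{n+1}$. Since $H^2(X,\Z)$ surjects onto the inverse limit of these groups, every class in $H^2(\overline D_1,\Z)$ extends to $X$. Finally, a null cycle in $D_1$ is nonzero in $H_2(\overline D_1,\R)$ by Proposition \ref{ray}, so some integral class on $\overline D_1$ is positive on it.
\end{proof}

It remains to correct this class along the negative curves.

\begin{proposition}\label{notfibred}
If $X$ is not fibred, it has a positive line bundle.
\end{proposition}
\begin{proof}
Take $a_0=0$ in situation (b), and take $a_0$ from Lemma \ref{integral} in situation (c).

By Lemma \ref{decomp}, the negative curves form a locally finite family. Each connected component $E$ of their union lies in some $D_n$, so it consists of finitely many curves $C_1,\dots,C_r$. The matrix $Q=(C_i\cdot C_j)$ is negative semidefinite by Corollary \ref{hodge}. It is irreducible, and its off-diagonal entries are nonnegative. By the Perron--Frobenius theorem, either $Q$ is negative definite, or its kernel is spanned by a vector $(m_i)$ of positive integers. In the second case $Z_E=\sum m_i[C_i]$ is a null cycle.

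The second case occurs for at most one $E$. Indeed, suppose that it occurs for $E\neq E'$, and let $u,u'$ be the potentials of $Z_E,Z_{E'}$ in a large $D_n$. By Lemmas \ref{collar} and \ref{nishino}, $u'=\lambda u$ near a boundary component. The function $u'-\lambda u$ is pluriharmonic on the connected set $D_n\setminus(E\cup E')$, so it vanishes identically. Then $Z_{E'}=\lambda Z_E$, which is absurd.

Suppose that there is a component $E$ of the second kind. Since $\langle a_0,Z_E\rangle>0$, we can choose positive rational numbers $b_i$ with $\sum m_ib_i=\langle a_0,Z_E\rangle$. The vector with entries $b_i-\langle a_0,C_i\rangle$ is orthogonal to the kernel of $Q$, so it lies in the image of $Q$. Hence there is a rational divisor $\Delta_E$, supported on $E$, such that
\begin{equation}\label{correct}
\langle a_0,C_i\rangle+\Delta_E\cdot C_i>0,\qquad i=1,\dots,r.
\end{equation}
Multiplying $a_0$ and $\Delta_E$ by a positive integer, we make $\Delta_E$ integral.

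For every other component $E$, the matrix $Q$ is invertible. So there is an integral divisor supported on $E$ which meets each $C_i$ positively, and a large multiple $\Delta_E$ of it satisfies \eqref{correct}.

The locally finite sum $\Delta=\sum\Delta_E$ is a divisor on $X$. The integral class $a=a_0+c_1(\OO(\Delta))$ is positive on every negative curve by \eqref{correct}. In situation (c), \eqref{orth} gives $\langle a,\tau\rangle=\langle a_0,\tau\rangle>0$. Theorem \ref{cone} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{fibred} and \ref{notfibred} and Theorem \ref{cone}, $X$ has a complete K\"ahler metric, and it has a positive line bundle exactly in cases (1) and (2). Takayama's theorem \cite{Ta} states that a weakly complete manifold of dimension $n$ with a positive line bundle embeds in $\PP^{2n+1}$. This gives the embeddings.
\end{proof}

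\medskip

We end with two consequences. The first concerns the surfaces which are furthest from being holomorphically convex, such as the surfaces of Grauert type in \cite{MST}.

\begin{corollary}
Let $X$ be a connected noncompact weakly complete surface whose holomorphic functions are all constant. Then $X$ embeds in $\PP^5$. In particular, its meromorphic functions separate points.
\end{corollary}
\begin{proof}
A noncompact Riemann surface has nonconstant holomorphic functions, so $X$ is not fibred.
\end{proof}

The second shows that the obstruction to projectivity lies entirely at infinity.

\begin{corollary}
Every relatively compact open subset of a connected noncompact weakly complete surface embeds in $\PP^5$.
\end{corollary}
\begin{proof}
We may assume that $X$ is fibred. Each $D_n$ is weakly complete, with exhaustion $-\log(c_n-\phi)$, and it is a union of fibres, only finitely many of which are singular or multiple. So its weights are bounded.
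\end{proof}

\begin{remark}
Case (3) of Theorem \ref{main} does occur. For every integer $n\geq1$, blow up $n$ distinct points of $\{n\}\times\PP^1$ in $\C\times\PP^1$. The resulting surface is fibred over $\C$, and $w(n)=n+1$. The restrictions on $X$ cannot be dropped either. A Hopf surface $H$ is compact and not K\"ahler, and $H\times\C$ is a noncompact weakly complete threefold which is not K\"ahler.
\end{remark}

Finally, by \cite[Theorem 1.3]{CX}, a connected complex surface with an arbitrary plurisubharmonic exhaustion also has a smooth one. With that result, which is not used elsewhere in this paper, Theorems \ref{main} and \ref{cone} hold with no regularity assumption on the exhaustion.

\end{document}
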